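# Isometries of one half of a Kac-Moody twin building

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct isometries of one half of a 2-spherical Kac-Moody twin building of indefinite type which do not normalize the complete Kac-Moody group. No such isometries exist in spherical or affine type. Over finite fields we obtain continuum many pairwise non-isomorphic simple locally compact groups with a BN-pair which all have the same building, for instance one of type $E_{10}$.

## 1 Introduction

Tits' generalization of the fundamental theorem of projective geometry says that an irreducible spherical building of algebraic origin and of rank at least 2 determines its group [Ti74, §5]. In particular, the group generated by the root groups is normal in the full automorphism group. The same holds for irreducible Bruhat-Tits buildings of dimension at least 2, as one sees in the building at infinity (cf. [We09]).

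A Kac-Moody group $G$ acts on a twin building $\Delta=(\Delta_+,\Delta_-,\delta_*)$, and in the 2-spherical case $\Delta$ is expected to be as rigid as a spherical building [Ti92]. The extension theorem for local isometries of $\Delta$ was proved by Mühlherr and Ronan under Condition (co) [MR95], and by Bischof and Mühlherr for all wall-connected twin buildings [BM23]. One first extends the local isometry to $\Delta_+$ (cf. [BCM21]). One then passes to $\Delta_-$, and for this the image of one chamber of $\Delta_-$ has to be given.

This leaves the question of what the isometries of $\Delta_+$ alone are. The obvious ones come from the *complete Kac-Moody group* $\overline G$, the closure of $G$ in $\operatorname{Aut}(\Delta_+)$, and from diagonal and field automorphisms. All of these normalize $\overline G$. The analogue of Tits' theorem would say that $\overline G$ is normal in $\operatorname{Aut}(\Delta_+)$. We show that this is false in indefinite type.

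**Main result:** Let $A$ be an indecomposable, symmetrizable, 2-spherical generalized Cartan matrix of indefinite type. Let $G$ be the split Kac-Moody group of type $A$ over a field $k$, and assume Condition (co).

(a) If the characteristic of $k$ is $0$, or is sufficiently large in terms of $A$, then $\overline G$ is not normal in $\operatorname{Aut}(\Delta_+)$.

(b) Let $k$ be finite, of any characteristic, and suppose that the diagram of $A$ has an untwisted affine subdiagram. Then $\overline G$ has $2^{\aleph_0}$ conjugates in $\operatorname{Aut}(\Delta_+)$. Moreover, there are $2^{\aleph_0}$ pairwise non-isomorphic topologically simple closed groups between $\overline G$ and $\operatorname{Aut}(\Delta_+)$.

These are Theorems 5.4, 4.5 and 4.7. A simply laced diagram of indefinite type always has an untwisted affine subdiagram, and Condition (co) holds for it over every field. This gives the following.

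**Corollary:** Fix a connected simply laced diagram of indefinite type, such as $E_{10}$, and a prime power $q$. There are $2^{\aleph_0}$ pairwise non-isomorphic compactly generated, topologically simple, locally compact groups having a BN-pair with $B$ compact and open, whose building is the Kac-Moody building of this type over $\mathbb F_q$.

Thus the classification of BN-pairs by their buildings, which works in spherical and affine type of higher rank, does not extend to type $E_{10}$. For large $q$ all these groups have property (T) by [DJ02]. They are new members of the class of groups studied in [CT26].

Large automorphism groups are familiar for buildings which are not 2-spherical, such as trees and right-angled buildings (cf. [RR06]). In the 2-spherical case the closest result known to us is due to Bischof [Bi25]. He constructs uncountably many RGD-systems of type $(4,4,4)$ over $\mathbb F_2$ with isomorphic halves, and leaves open whether the resulting simple locally compact groups are distinct. His construction depends on the failure of Condition (co). Uncountably many compactly generated simple locally compact groups were first obtained by Smith [Sm17], using trees, and uncountably many local isomorphism types are constructed in [C+26].

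Our isometries come from embeddings of the negative nilradical $\mathfrak n^-$ into the Kac-Moody algebra $\mathfrak g$ which replace one generator $f_o$ by $f_o+ze_\gamma$, where $\gamma$ is a positive root. These embeddings do not preserve $\mathfrak n^-$, so they are not seen in the description of its derivations in [MZ08]. An infinitesimal trace of the phenomenon is known from tensor hierarchy algebras. There the Virasoro generator $L_1$ of an affine subalgebra leads to a non-split extension of the adjoint module [CP22]. In Section 4 we use the idea of a prescribed local action, due to Burger and Mozes [BuM00].

We do not determine $\operatorname{Aut}(\Delta_+)$, and we make no claim about local isomorphism types. In small positive characteristic we treat only the situation of (b).

### Content of the paper

Section 2 describes chambers as families of lines in a highest weight module. Section 3 contains the construction of the isometries (Theorem 3.4) and of simple overgroups of $\overline G$. In Section 4 we lift the Nottingham group from an affine residue to $\Delta_+$ and prove (b). In Section 5 we prove (a).

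## 2 Preliminaries

### Kac-Moody algebras

**2.1 Convention.** Throughout, $A=(a_{ij})_{i,j\in I}$ is an indecomposable symmetrizable generalized Cartan matrix which is not of finite type. We assume that $A$ is *2-spherical*, i.e. $a_{ij}a_{ji}\le 3$ for $i\ne j$. An edge $\{i,j\}$ of the diagram is *simple*, *double* or *triple* if this product is $1$, $2$ or $3$.

Let $\mathfrak g$ be the Kac-Moody algebra of $A$ over $\mathbb Q$, as in [Ka90]. It has Chevalley generators $e_i,f_i$, linearly independent simple roots $\alpha_i$, and coroots $h_i$ with $\alpha_j(h_i)=a_{ij}$. We write $Q$ for the root lattice, $Q_+$ for its positive cone, $\Phi$ for the set of all roots, real and imaginary, and $W=\langle s_i\mid i\in I\rangle$ for the Weyl group. For $J\subseteq I$ we have the corresponding objects $A_J$, $Q_J$, $W_J$ and $\Phi_J=\Phi\cap Q_J$.

For each real root $\alpha$ let $e_\alpha$ be one of the two Chevalley basis vectors of $\mathfrak g_\alpha$, with $e_{\alpha_i}=e_i$ and $e_{-\alpha_i}=f_i$. We put $x^{(n)}=x^n/n!$. The invariant form is denoted by $(\,,)$, and $(\nu,\nu)$ is the *norm* of $\nu\in Q$. We use the following facts from [Ka90].

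* **(K1)** The algebra $\mathfrak n^-$ is presented by the generators $f_i$ and the relations $(\operatorname{ad}f_i)^{1-a_{ij}}f_j=0$. For $\lambda$ dominant integral, the irreducible highest weight module $L(\lambda)$ is isomorphic to $U(\mathfrak n^-)/\sum_iU(\mathfrak n^-)f_i^{\lambda(h_i)+1}$ as an $\mathfrak n^-$-module (Theorem 9.11, Corollary 10.4).
* **(K2)** Every root lies in $\pm Q_+$. For $i\neq j$ the element $\alpha_j+(1-a_{ij})\alpha_i$ is not a root. No root in $\Phi_J$ has larger norm than all $\alpha_j$ with $j\in J$ (Chapter 5).
* **(K3)** The form pairs $\mathfrak g_\nu$ and $\mathfrak g_{-\nu}$ non-degenerately, and $\lambda([y,y'])=(y,y')(\lambda,\nu)$ for $y\in\mathfrak g_\nu$, $y'\in\mathfrak g_{-\nu}$ (Theorem 2.2).

We call $\beta\in Q_+$ *antidominant* if $\beta(h_i)\le0$ for all $i\in I$.

**2.2 Lemma.** *Let $\beta$ be antidominant and $w\in W$. Then $w\beta\in\beta+Q_+$. If $K\subseteq I$ contains all $i$ with $\beta(h_i)=0$ and $w\notin W_K$, then $w\beta\notin Q_K$.*

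*Proof.* For a reduced expression $w=s_{i_1}\cdots s_{i_m}$ we have
$$w\beta=\beta-\sum_{l=1}^m\beta(h_{i_l})\,s_{i_1}\cdots s_{i_{l-1}}\alpha_{i_l},$$
and all roots in this sum are positive. If $l$ is minimal with $i_l\notin K$, then the $l$-th term contributes a positive multiple of $\alpha_{i_l}$. ∎

Choose weights $\omega_j$ with $\omega_j(h_i)=\delta_{ij}$. Put $V_{\mathbb Q}=\bigoplus_{j\in I}L(\omega_j)$, with highest weight vectors $v_j$. The vectors $f_{i_1}^{(n_1)}\cdots f_{i_m}^{(n_m)}v_j$ span a lattice $V_{\mathbb Z}$ which is stable under all $e_\alpha^{(n)}$.

A vector of weight $\omega_j-\nu$ in the $j$-th summand has *depth* $\nu\in Q_+$. The vectors whose depth has height at most $d$ span a subspace $V_{\le d}$ of finite dimension. An operator has *degree* $\mu\in Q$ if it preserves each summand and adds $\mu$ to the weights. The degree is *positive* if $\mu\in Q_+\setminus\{0\}$. This terminology applies over every ring of coefficients.

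### Kac-Moody groups

**2.3 Convention.** From now on $k$ is a field. We assume $|k|\ge3$ if the diagram has a double edge, and $|k|\ge4$ if it has a triple edge. Then the twin building below satisfies Condition (co): the set of chambers opposite a given chamber is connected [MR95, Section 1].

Let $G$ be the simply connected split Kac-Moody group of type $A$ over $k$ (cf. [Ti87], [Ma18, Chapter 7]). It has root groups $U_\alpha=\{x_\alpha(c)\mid c\in k\}$ for the real roots $\alpha$, a torus $T$, and subgroups $U_\pm$ and $B_\pm=TU_\pm$. It acts on $V:=V_{\mathbb Z}\otimes k$ by $x_\alpha(c)=\sum_nc^ne_\alpha^{(n)}$. We write $\dot w$ for a representative of $w\in W$, and put $G_J=\langle U_{\pm\alpha_j}\mid j\in J\rangle$.

Let $\Delta=(\Delta_+,\Delta_-,\delta_*)$ be the twin building of $G$, with standard pair $(c_+,c_-)$ of opposite chambers. The $J$-residue of $c_+$ is $R_J(c_+)=G_Jc_+$.

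We denote by $\operatorname{Aut}(\Delta_+)$ the group of isometries of $\Delta_+$, with the topology of uniform convergence on balls. The closure of the image of $G$ is $\overline G$. So an isometry lies in $\overline G$ if and only if it agrees on each ball with some element of $G$. If $k$ is finite, then $\operatorname{Aut}(\Delta_+)$ is locally compact and second countable, and chamber stabilizers are compact and open.

**2.4 Lemma.** *The following hold.*

(a) *Each chamber of $\Delta_+$ has the form $u\dot wc_+$ with $u\in U_-$ and $w\in W$.*

(b) *The group $U_-$ is generated by the groups $U_{-\alpha_i}$, $i\in I$.*

(c) *The group $G$ is perfect.*

*Proof.* Assertion (a) is the Birkhoff decomposition. The group $U_-$ is simply transitive on the connected set $c_-^{\mathrm{op}}$ [AB08, Corollary 8.32], and the chambers of $c_-^{\mathrm{op}}$ in the $i$-panel of $c_+$ form the orbit $U_{-\alpha_i}c_+$. This gives (b). Finally, $G$ is generated by the groups $G_{\{i,j\}}$ for the edges $\{i,j\}$, and these are perfect by Convention 2.3. ∎

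Assertions (a) and (b) also apply to $G_J$ and $R_J(c_+)$.

### Chambers as families of lines

We call $g\cdot kv_j\subseteq V$ the *$j$-th line* of the chamber $gc_+$.

**2.5 Lemma.** *The following hold.*

(a) *A chamber is determined by its lines. Two chambers lie in a common $i$-panel if and only if their $j$-th lines agree for all $j\ne i$. The $i$-th lines of the chambers of an $i$-panel are precisely the lines of a 2-dimensional subspace of $V$.*

(b) *The lines of all chambers in a given ball lie in some $V_{\le d}$.*

(c) *An operator with degree in $Q_+\setminus Q_J$ annihilates the lines of all chambers in $R_J(c_+)$.*

*Proof.* The stabilizer of $kv_j$ contains $B_+$, and it contains $\dot s_i$ exactly for $i\neq j$. Hence it is the standard parabolic subgroup of type $I\setminus\{j\}$. The $i$-th lines of the $i$-panel of $c_+$ are spanned by $f_iv_i$ and by the vectors $v_i+cf_iv_i$. This proves (a).

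Assertion (b) follows from the Bruhat decomposition, since $B_+$ preserves each $V_{\le d}$. For (c), note that $G_J$ preserves the span of the vectors with depth in $Q_J$, and that the operator annihilates this span. ∎

## 3 Deformations and isometries

### Deformation data

**3.1 Definition.** Let $o\in I$ and let $\Gamma$ be a non-empty set of positive real roots. Put $\Gamma^*=\Gamma\cup\{-\alpha_o\}$. The pair $(o,\Gamma)$ is a *deformation datum* if the following hold.

* **(D1)** For each $\gamma\in\Gamma$ the element $\gamma+\alpha_o$ is antidominant.
* **(D2)** For $i\ne o$ and $\zeta_1,\zeta_2,\ldots\in\Gamma^*$, none of the following elements lies in $\Phi\cup\{0\}$:
$$\zeta_1+\zeta_2,\qquad \zeta_1-(1-a_{io})\alpha_i,\qquad \zeta_1+\dots+\zeta_{1-a_{oi}}-\alpha_i.$$

By (K2), the requirement in (D2) always holds when all $\zeta_l$ are equal to $-\alpha_o$.

**3.2 Lemma.** *A deformation datum for $A_J$, where $J\subseteq I$, is a deformation datum for $A$.*

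*Proof.* Let $i\notin J$. Then $(\gamma+\alpha_o)(h_i)\le0$ is clear. Consider an element in (D2) which involves $\alpha_i$ and some $\gamma\in\Gamma$. Its coefficient at $i$ is negative. By (D1) we have $\gamma\neq\alpha_o$, so it has a positive coefficient at some node of $J\setminus\{o\}$. Hence it is neither a root nor zero. ∎

**3.3 Lemma.** *Let $A_J$ be of affine type $X_N^{(r)}$ with null root $\delta$, and let $o\in J$. Let $\Gamma$ be a non-empty subset of $\{nr\delta-\alpha_o\mid n\ge1\}$. Then $(o,\Gamma)$ is a deformation datum.*

*Proof.* We may work in $A_J$, where (D1) is clear. The set of real roots and the set $\Phi_J\cup\{0\}$ are invariant under translation by $r\delta$ [Ka90, Proposition 6.3]. Each element in (D2) is congruent modulo $r\delta$ to one in which all $\zeta_l$ equal $-\alpha_o$. ∎

### The associated isometries

For a finitely supported map $m:\Gamma\to\mathbb N_0$ we put $\beta_m=\sum_\gamma m(\gamma)(\gamma+\alpha_o)$ and $z^m=\prod_\gamma z_\gamma^{m(\gamma)}$.

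**3.4 Theorem.** *Let $(o,\Gamma)$ be a deformation datum. There are operators $\Theta_m$ of degree $\beta_m$ on $V_{\mathbb Z}$, with $\Theta_0=1$, such that for each $z=(z_\gamma)\in k^\Gamma$ the operator $\Theta=\Theta(z):=\sum_mz^m\Theta_m$ on $V$ is invertible and has the following properties.*

(a) *It commutes with $U_{-\alpha_i}$ for $i\ne o$, and*
$$\Theta\,x_{-\alpha_o}(c)\,\Theta^{-1}=x_{-\alpha_o}(c)\prod_{\gamma\in\Gamma}x_\gamma(z_\gamma c).$$

(b) *It induces an isometry of $\Delta_+$ which fixes the chambers $\dot wc_+$ for all $w\in W$.*

(c) *In $\operatorname{Aut}(\Delta_+)$ we have $\Theta U_-\Theta^{-1}\le\overline G$.*

*Proof.* We first regard the $z_\gamma$ as indeterminates. On $V_{\mathbb Q}[z]$ we define
$$F_o=f_o+\sum_{\gamma\in\Gamma}z_\gamma e_\gamma,\qquad F_i=f_i\quad(i\ne o).$$
On any given vector the sum is finite. By (D2) the summands of $F_o$ commute with each other, and
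$$(\operatorname{ad}F_i)^{1-a_{io}}F_o=0=(\operatorname{ad}F_o)^{1-a_{oi}}F_i\qquad(i\neq o).$$
Thus the $F_i$ satisfy the Serre relations. Since each $e_\gamma$ commutes with $f_o$ and annihilates $v_j$, we have $F_i^nv_j=f_i^nv_j$ for all $i,j,n$. By (K1) there is therefore a $\mathbb Q[z]$-linear operator $\Theta$ with
$$\Theta v_j=v_j,\qquad\Theta f_i=F_i\Theta.\tag{3.1}$$

As the summands of $F_o$ commute, $F_o^{(n)}$ is a sum of products of the operators $f_o^{(l)}$ and $z_\gamma^le_\gamma^{(l)}$. Hence $\Theta$ maps $V_{\mathbb Z}$ into $V_{\mathbb Z}[z]$. When we expand $F_{i_1}^{(n_1)}\cdots F_{i_l}^{(n_l)}v_j$, each factor $z_\gamma$ comes from replacing an $f_o$ by $e_\gamma$. So the coefficient $\Theta_m$ of $z^m$ has degree $\beta_m$, and $\Theta_0=1$.

Now we specialize $z$ to an element of $k^\Gamma$. The operator $\Theta$ is unipotent on each $V_{\le d}$ and hence invertible. Multiplying the identity $\Theta f_i^{(n)}=F_i^{(n)}\Theta$ by $c^n$ and summing over $n$ gives (a).

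On each $V_{\le d}$ almost all factors of the product in (a) act trivially. By Lemma 2.5(b), the right-hand side of (a) therefore induces an element of $\overline G$; its inverse is obtained by replacing $c$ by $-c$. By Lemma 2.4(b), the operator $\Theta u\Theta^{-1}$ induces an element of $\overline G$ for every $u\in U_-$.

For $m\ne0$ the element $\beta_m$ is non-zero and antidominant. So $\dot w^{-1}\Theta_m\dot w$ has positive degree $w^{-1}\beta_m$ by Lemma 2.2, and it annihilates $v_j$. Hence $\Theta$ fixes $\dot wv_j$. It follows that $\Theta$ maps the lines of the chamber $u\dot wc_+$ to those of the chamber $(\Theta u\Theta^{-1})\dot wc_+$. By Lemma 2.4(a), $\Theta$ induces an injective map from $\Delta_+$ to itself.

By Lemma 2.5(a) this map sends each $i$-panel into an $i$-panel, and it does so surjectively because $\Theta$ is linear and injective. Its image is thus closed under adjacency, and so it is all of $\Delta_+$. A bijection which preserves $i$-adjacency for all $i$ is an isometry [AB08, Lemma 5.61]. This proves (b) and (c). ∎

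### Simple overgroups

The following is a variant of Tits' simplicity argument [Ti64].

**3.5 Proposition.** *Let $k$ be finite and let $\mathcal T$ be a set of isometries as in Theorem 3.4. Let $L\le\operatorname{Aut}(\Delta_+)$ be the closure of the group generated by the conjugates of $G$ under $\langle G,\mathcal T\rangle$. Then $L$ contains $\overline G$, is compactly generated and is topologically simple. It has a BN-pair with building $\Delta_+$ in which $B$ is compact and open.*

*Proof.* Since $L$ contains the image of $G$, it is Weyl-transitive, and the stabilizer of the standard apartment is transitive on the chambers of that apartment. So $L$ has a BN-pair with $B=\operatorname{Stab}_L(c_+)$ [AB08, Lemma 6.13 and Theorem 6.56]. It is generated by $B$ and the $\dot s_i$.

By Lemma 2.5(a) every panel is a projective line over $k$. The elements of $G$ and of $\mathcal T$ act linearly on $V$, so they induce projective maps between panels. This property passes to products and limits, and hence to $L$.

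Let $B_n$ be the pointwise stabilizer in $L$ of the ball of radius $n$ about $c_+$. Then $B_n/B_{n+1}$ embeds in a product of point stabilizers of $\mathrm{PGL}_2(k)$, and is therefore solvable. Thus $B$ is prosolvable.

Let $Z\ne1$ be a closed normal subgroup of $L$. As $W$ is irreducible, we have $L=ZB$ [AB08, Lemma 6.61], so $L/Z$ is prosolvable. The conjugates of $G$ are perfect and therefore have trivial image in $L/Z$. They generate a dense subgroup of $L$, so $Z=L$. ∎

## 4 Affine residues

**4.1 Convention.** In this section $k=\mathbb F_q$ has characteristic $p$, and $J$ is a proper subset of $I$ such that $A_J$ is of untwisted affine type. We put $R=R_J(c_+)$ and $K=k(\!(t)\!)$.

Let $0\in J$ be the affine node, and let $\mathbf H$ be the simply connected Chevalley group of type $A_{J\setminus\{0\}}$. Let $\theta$ be its highest root, so that $\delta=\alpha_0+\theta$. The residue $R$ is the Bruhat-Tits building of $\mathbf H(K)$. For a suitable choice of signs, $x_{\alpha+n\delta}(c)$ acts on $R$ as the element $x_\alpha(ct^n)$ of $\mathbf H(K)$, for each root $\alpha$ of $\mathbf H$ (cf. [IM65], [Ma18, Chapter 7]).

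Let $H$ be the image of $\mathbf H(K)$ in $\operatorname{Aut}(R)$. It is closed, non-compact and simple [Ti64], and the image of $G_J$ is dense in it.

The group of continuous $k$-automorphisms of $K$ is $\mathcal N\rtimes k^\times$. Here $k^\times$ rescales $t$, and the *Nottingham group* $\mathcal N$ consists of the automorphisms $\varphi$ with $\varphi(t)\in t+t^2k[\![t]\!]$. The group $\mathbf H_{\rm ad}(K)\rtimes(\mathcal N\rtimes k^\times)$ acts on $R$. It contains $H$ as a normal subgroup with trivial centralizer, so this action is faithful.

Let $\mathbf T_{\rm ad}$ be the standard torus of $\mathbf H_{\rm ad}$. The compact group $\mathbf T_{\rm ad}(k)\times(\mathcal N\rtimes k^\times)$ acts continuously on $R$ and fixes the standard apartment pointwise. For a closed subgroup $N\le\mathcal N$ which is centralized by $k^\times$ we put
$$M_N=H\cdot(\mathbf T_{\rm ad}(k)\times k^\times\times N).$$
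This is a closed subgroup of $\operatorname{Aut}(R)$ with $M_N\cap\mathcal N=N$. We write $M_1$ if $N$ is trivial.

**4.2 Lemma.** *The stabilizer of $R$ in $G$ acts on $R$ by elements of $M_1$.*

*Proof.* The stabilizer is generated by $G_J$, by $T$, and by the $U_\alpha$ with $\alpha$ positive and not in $\Phi_J$. The group $G_J$ acts through $H$, and these $U_\alpha$ act trivially by Lemma 2.5(c).

For $h\in T$ there is an element of $\mathbf T_{\rm ad}(k)\times k^\times$ which acts in the same way by conjugation on the groups $U_{\pm\alpha_j}$, $j\in J$. Both fix $c_+$, so they agree on $R=G_Jc_+$. ∎

### Lifting the Nottingham group

By Lemma 3.3, the node $0$ and the roots $\theta+n\delta=(n+1)\delta-\alpha_0$, $n\ge0$, form a deformation datum. For $\varphi\in\mathcal N$ write
$$\frac1{\varphi(t)}=t^{-1}+\sum_{n\ge0}z_nt^n.$$
Let $\Theta_\varphi$ be the isometry of Theorem 3.4 with parameters $z_{\theta+n\delta}=z_n$. We denote by $J^\perp$ the set of nodes outside $J$ which are not adjacent to $J$.

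**4.3 Proposition.** *For $w\in W$ the isometry $\Theta_\varphi^w:=\dot w^{-1}\Theta_\varphi\dot w$ stabilizes $R$.*

(a) *If $w\in W_{J^\perp}$ and $\dot w\in G_{J^\perp}$, then $\Theta_\varphi^w$ induces $\varphi$ on $R$. In particular, $\Theta_\varphi$ extends $\varphi$.*

(b) *If $w\notin W_{J\cup J^\perp}$, then $\Theta_\varphi^w$ induces the identity on $R$.*

*Proof.* By Theorem 3.4(b), $\Theta_\varphi^w$ fixes the standard apartment pointwise, so it stabilizes $R$.

In (a) the element $\dot w$ centralizes $G_J$. By Theorem 3.4(a), $\Theta_\varphi^w$ commutes with $U_{-\alpha_j}$ for $j\in J\setminus\{0\}$. On $R$ it conjugates $x_{-\alpha_0}(c)=x_\theta(ct^{-1})$ to
$$x_\theta(ct^{-1})\prod_{n\ge0}x_\theta(cz_nt^n)=x_\theta(c/\varphi(t)).$$
The automorphism $\varphi$ of $R$ has the same properties and also fixes the standard apartment of $R$. By Lemma 2.4(a) and (b), applied to $G_J$, the two maps agree on $R$.

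In (b), the homogeneous components of $\Theta_\varphi^w-1$ have degrees $nw^{-1}\delta$ with $n\ge1$. We have $\delta(h_i)=0$ exactly for $i\in J\cup J^\perp$. So these degrees lie in $Q_+\setminus Q_J$ by Lemma 2.2, and Lemma 2.5(c) applies. ∎

### Prescribed local action

Let $N\le\mathcal N$ be closed and centralized by $k^\times$. We define $X_N$ as the set of all $g\in\operatorname{Aut}(\Delta_+)$ such that
$$(y^{-1}gx)|_R\in M_N\qquad\text{for all }x,y\in G\text{ with }gxR=yR.$$
The group $G$ is transitive on the $J$-residues and $M_N$ is closed, so $X_N$ is a closed subgroup. By Lemma 4.2 it contains $\overline G$. The same lemma shows that it suffices to check the condition for one pair $(x,y)$ for each $J$-residue $xR$.

**4.4 Lemma.** *For $\varphi\in N$ we have $\Theta_\varphi\in X_N$.*

*Proof.* By Lemma 2.4(a), each $J$-residue is of the form $xR$ with $x=u\dot w$ and $u\in U_-$. We may change $w$ within $wW_J$. Since $W_{J\cup J^\perp}=W_{J^\perp}\times W_J$, we may assume that one of the two cases of Proposition 4.3 applies.

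By Theorem 3.4(c) the element $\bar u=\Theta_\varphi u\Theta_\varphi^{-1}$ lies in $\overline G$, and $\Theta_\varphi x=\bar u\dot w\,\Theta_\varphi^w$. Choose $y\in G$ with $yR=\bar u\dot wR$. Then
$$(y^{-1}\Theta_\varphi x)|_R=(y^{-1}\bar u\dot w)|_R\cdot\Theta_\varphi^w|_R.$$
The first factor lies in $M_N$ because $\overline G\le X_N$. The second factor is $\varphi$ or the identity. ∎

As $A$ is indecomposable, there is a node outside $J\cup J^\perp$. We fix one and denote the corresponding simple reflection by $s$.

**4.5 Theorem.** *The groups $\Theta_\varphi\overline G\Theta_\varphi^{-1}$, $\varphi\in\mathcal N$, are pairwise distinct.*

*Proof.* Suppose that $g=\Theta_\varphi^{-1}\Theta_\psi$ normalizes $\overline G$. Then $g\dot s^{-1}g^{-1}\dot s$ lies in $\overline G\le X_1$. By Proposition 4.3, $g$ induces $\varphi^{-1}\psi$ on $R$, while $\dot s^{-1}g^{-1}\dot s$ induces the identity. Hence $\varphi^{-1}\psi\in M_1\cap\mathcal N=1$. ∎

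If $\varphi$ is close to the identity, then $\Theta_\varphi$ fixes a large ball about $c_+$, by Lemma 2.5(b). Still, for $\varphi\ne1$ it does not extend to $\Delta$, since automorphisms of $\Delta$ permute the root groups and so normalize $\overline G$. Hence the admissible pair of chambers used in [BM23, Section 5] cannot be replaced by any condition on a ball in $\Delta_+$.

### Continuum many simple groups

Let $L_N$ be the group of Proposition 3.5 for $\mathcal T=\{\Theta_\varphi\mid\varphi\in N\}$. We recover $N$ from the topological group $L_N$, up to countably many possibilities.

**4.6 Proposition.** *The stabilizer $P$ of $R$ in $L_N$ is open and compactly generated. It has a largest compact normal subgroup $C$, and $P/C$ has a smallest non-trivial normal subgroup. The quotient of $P/C$ by this subgroup is a second countable profinite group with an open subgroup isomorphic to $N$.*

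*Proof.* The group $P$ is generated by the stabilizer of $c_+$ and the $\dot s_j$ with $j\in J$. Let $C$ be the kernel of its action on $R$. The stabilizer of $c_+$ is compact and open. Hence $C$ is compact, and $P/C$ is isomorphic to its image $\bar P$, which is closed in $\operatorname{Aut}(R)$. In particular $H\le\bar P$.

By Lemma 4.4 we have $L_N\le X_N$, so $\bar P\le M_N$. For $\varphi\in N$ the element $(\Theta_\varphi\dot s^{-1}\Theta_\varphi^{-1})\dot s$ lies in $L_N$, and by Proposition 4.3 it induces $\varphi$ on $R$. Thus
$$HN\le\bar P\le M_N.$$

The group $H$ is simple and normal in $\bar P$, and its centralizer is trivial. So every non-trivial normal subgroup of $\bar P$ contains $H$. As $H$ is not compact, $C$ is the largest compact normal subgroup of $P$. Finally, $N$ maps isomorphically onto a closed subgroup of finite index in $\bar P/H$. ∎

**4.7 Theorem.** *The topologically simple groups $L_N$ fall into $2^{\aleph_0}$ isomorphism classes.*

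*Proof.* We first produce enough groups $N$. Put $\tau=t^{q-1}$. An automorphism $\tau\mapsto\tau g(\tau)$ of $k(\!(\tau)\!)$ with $g(0)=1$ has a unique extension in $\mathcal N$, namely $t\mapsto t\,g(t^{q-1})^{1/(q-1)}$. This embeds the Nottingham group of $k(\!(\tau)\!)$ as a closed subgroup of $\mathcal N$ which is centralized by $k^\times$.

By a theorem of Camina [Ca97], every second countable pro-$p$ group is isomorphic to a closed subgroup of the Nottingham group of $\mathbb F_p(\!(\tau)\!)$. So every such group occurs as $N$. This includes the $2^{\aleph_0}$ pairwise non-isomorphic groups $\prod_{n\in Y}\mathbb Z/p^n\mathbb Z$, where $Y\subseteq\{1,2,\ldots\}$.

A second countable, totally disconnected, locally compact group has only countably many compactly generated open subgroups. Indeed, each of them is generated by one of the countably many compact open subgroups and finitely many elements of a fixed countable dense set. Also, a second countable profinite group has only countably many open subgroups.

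By Proposition 4.6, a given isomorphism class of topological groups therefore contains $L_N$ for at most countably many isomorphism classes of $N$. The claim follows. ∎

## 5 Arbitrary indefinite type

### Outer deformation data

**5.1 Definition.** Let $(o,\{\gamma\})$ be a deformation datum and put $\beta=\gamma+\alpha_o$. We call the datum *outer* if there is no $x\in\mathfrak g_\beta$ with
$$[x,f_o]=e_\gamma,\qquad[x,f_i]=0\quad(i\ne o).\tag{5.1}$$

**5.2 Lemma.** *Let $J'\subseteq I\setminus\{o\}$ be connected and of finite type. Let $\gamma$ be a positive root of maximal norm in $\Phi_{J'}$ such that $\gamma+\alpha_o$ is antidominant. Then $(o,\{\gamma\})$ is an outer deformation datum.*

*Proof.* By Lemma 3.2 it suffices to check (D2) for $i\in J'$. If $\gamma=\alpha_i$, then (D1) gives $a_{io},a_{oi}\le-2$, which is excluded. So the support of $\gamma$ has at least two nodes. Consequently an element in (D2) involving both $\gamma$ and $-\alpha_o$ has coefficients of both signs.

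It remains to consider $2\gamma$, $\gamma-m\alpha_i$ and $n\gamma-\alpha_i$, where $m=1-a_{io}$ and $n=1-a_{oi}$. These lie in $Q_{J'}$, so it suffices to show that their norms exceed $\ell:=(\gamma,\gamma)$. This is clear for $2\gamma$.

By (D1) we have $\gamma(h_i)\le m-1$. Hence the norm $\ell+m(m-\gamma(h_i))(\alpha_i,\alpha_i)$ of $\gamma-m\alpha_i$ exceeds $\ell$. If $n=1$, then $m=1$ and the third element equals the second. If $n\ge2$, we use $2(\gamma,\alpha_i)\le\ell$, which holds because $\gamma\neq\alpha_i$ has maximal norm. The norm of $n\gamma-\alpha_i$ is then larger than $n(n-1)\ell$. This proves (D2).

Suppose that $x$ satisfies (5.1). The vector $e_{-\gamma}$ lies in the subalgebra generated by the $f_i$ with $i\neq o$, so $[x,e_{-\gamma}]=0$. Hence
$$(e_\gamma,e_{-\gamma})=([x,f_o],e_{-\gamma})=-(f_o,[x,e_{-\gamma}])=0,$$
which contradicts (K3). ∎

**5.3 Proposition.** *There exists an outer deformation datum.*

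*Proof.* Let $J\subseteq I$ be minimal such that $W_J$ is infinite. Then $|J|\ge3$, and the Coxeter diagram of $J$ is affine or compact hyperbolic [Hu90, Sections 6.8 and 6.9].

In the first case $A_J$ is of affine type $X_N^{(r)}$. We take any $o\in J$ and $\gamma=r\delta-\alpha_o$, which gives a deformation datum by Lemma 3.3. In the loop realization [Ka90, Theorems 7.4 and 8.3], each $x\in\mathfrak g_{r\delta}$ has the form $h\otimes t^r$, where $h$ lies in a Cartan subalgebra on which $\delta$ vanishes. For $j\in J$ we have $[x,f_j]=0$ if and only if $\alpha_j(h)=0$. All coefficients of $\delta$ are positive. So if $[x,f_j]=0$ for all $j\in J\setminus\{o\}$, then also $[x,f_o]=0$. Thus the datum is outer.

In the second case all labels lie in $\{2,3,4,6\}$. By the classification, the diagram is a triangle, a path with labels $(4,6)$ or $(6,6)$, or a cycle with labels $(3,3,3,4)$, $(3,4,3,4)$ or $(3,3,3,3,4)$.

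Since $A$ is symmetrizable, the ratios of the norms of adjacent simple roots multiply to $1$ around any cycle. This excludes the cycles $(3,3,3,4)$ and $(3,3,3,3,4)$, and it forces a triangle to have a simple edge. For a path we distinguish whether or not the middle node is the long node of a triple edge. We arrive at the following list, in which norms are given up to a common factor and $\beta=\gamma+\alpha_o$.

| Diagram | $\gamma$ | $\beta(h_o),\ \beta(h_i),\ \beta(h_j),\ldots$ |
|---|---|---|
| triangle $o,i,j$ with $\{i,j\}$ simple | $\alpha_i+\alpha_j$ | $2+a_{oi}+a_{oj},\ 1+a_{io},\ 1+a_{jo}$ |
| path $o,i,j$ with $a_{ji}=-3$ | $2\alpha_i+3\alpha_j$ | $2+2a_{oi},\ 1+a_{io},\ 0$ |
| path $o,i,j$ with $a_{io}=-3$, $a_{ij}=-e$, $e\in\{2,3\}$ | $e\alpha_i+\alpha_j$ | $2-e,\ e-3,\ 2-e$ |
| cycle $o,i,j,l$ with norms $2,2,1,1$ | $\alpha_i+2\alpha_j+2\alpha_l$ | $-1,\ -1,\ 0,\ 0$ |
| path $o,i,j$ with norms $6,2,1$ | $\alpha_o+6\alpha_i+6\alpha_j$ | $-2,\ 0,\ 0$ |

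In every row $\beta$ is antidominant. In the first four rows Lemma 5.2 applies with $J'=J\setminus\{o\}$.

In the last row we have $(\alpha_o,\alpha_i)=-3$, $(\alpha_i,\alpha_j)=-1$ and $\gamma=s_is_js_i\alpha_o$. The elements of (D2) for $A_J$ which involve $\gamma$ are
$$2\gamma,\quad\gamma-\alpha_o,\quad\gamma-4\alpha_i,\quad\gamma-\alpha_j,\quad2\gamma-\alpha_i,\quad\gamma-\alpha_o-\alpha_i.$$
Their norms are $24,36,14,7,14,26$, which all exceed $6$. By (K2) and Lemma 3.2 we have a deformation datum.

To see that it is outer, put $D=(\operatorname{ad}f_i)^3(\operatorname{ad}f_j)^6(\operatorname{ad}f_i)^3$. The three factors are applied in turn to vectors of weight $3$, $6$ and $3$ for the respective copies of $\mathfrak{sl}_2$. So $Df_o$ is a non-zero element of $\mathfrak g_{-\gamma}$. The operator $D$ is a palindromic product of twelve skew-adjoint operators, hence self-adjoint.

If $x$ satisfies (5.1), then $\operatorname{ad}x$ commutes with $D$, and
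$$(e_\gamma,Df_o)=([x,f_o],Df_o)=-(f_o,D[x,f_o])=-(Df_o,e_\gamma).$$
Thus $(e_\gamma,Df_o)=0$, which contradicts (K3). ∎

### The complete Kac-Moody group is not normal

**5.4 Theorem.** *Let $A$ be of indefinite type. There is an integer $p_0$, depending only on $A$, such that $\overline G$ is not normal in $\operatorname{Aut}(\Delta_+)$ whenever the characteristic of $k$ is $0$ or at least $p_0$.*

*Proof.* Let $(o,\{\gamma\})$ be an outer deformation datum. Put $\beta=\gamma+\alpha_o$, let $d$ be the height of $\beta$, and put $E=V_{\le d}$. Theorem 3.4 gives operators $\Theta(z)=\sum_nz^n\Theta_n$, where $\Theta_n$ has degree $n\beta$. Comparing coefficients of $z$ in (3.1), we get $[\Theta_1,f_i]=\delta_{io}e_\gamma$. Since $A$ is of indefinite type, there is a node $l$ with $b:=\beta(h_l)\ne0$ [Ka90, Theorem 4.3].

*Step 1: over $\mathbb Q$, no $x\in\mathfrak g_\beta$ agrees with $\Theta_1$ on $E$.* Suppose that $x$ does. Then $y=[x,f_i]-\delta_{io}e_\gamma$ lies in $\mathfrak g_\nu$, where $\nu=\beta-\alpha_i$, and it annihilates $V_{\le d-1}$.

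If $y\ne0$, then $\nu$ is a positive root of height $d-1$. Choose $j$ in the support of $\nu$, and $y'\in\mathfrak g_{-\nu}$ with $(y,y')\ne0$. By (K3) we have $yy'v_j=(y,y')(\omega_j,\nu)v_j\ne0$, although $y'v_j\in V_{\le d-1}$. Hence $y=0$ for every $i$. So $x$ satisfies (5.1), a contradiction.

*Step 2: the choice of $p_0$.* Let $\mathfrak m$ be the Lie subring of $\mathfrak g$ generated by the $e_\alpha$ for the positive real roots $\alpha$. It is graded and preserves $V_{\mathbb Z}$, and $\mathfrak m_\beta$ is a finitely generated abelian group. We choose $p_0>\max(d,|b|+1)$ so large that the following hold for all fields $k$ as in the statement.

(i) No element of $\mathfrak m_\beta\otimes k$ agrees with $\Theta_1$ on $E$.

(ii) The span of the vectors $x_{-\alpha_{i_1}}(c_1)\cdots x_{-\alpha_{i_m}}(c_m)v_j$, with $m\le d$ and $c_1,\dots,c_m\in k$, contains $E$.

We can achieve (i) by Step 1: a finite system of linear equations over $\mathbb Z$ without a rational solution has no solution in characteristic $0$ or in large characteristic. The vectors in (ii) are the values of finitely many polynomial maps, whose coefficients include a spanning set of $E$. So (ii) holds once $|k|$ exceeds their degrees.

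*Step 3: a commutator.* Choose $\lambda\in k^\times$ with $\lambda^b\neq1$. Let $h\in T$ be the element which acts on the weight $\mu$ by $\lambda^{\mu(h_l)}$. We put
$$\Psi=h\,\Theta(1)\,h^{-1}\,\Theta(1)^{-1}=\Theta(\lambda^b)\,\Theta(1)^{-1}.$$
On $E$ we have $\Psi=1+(\lambda^b-1)\Theta_1$. If $\overline G$ were normal, it would contain $\Psi$. We show that it does not.

Suppose that $g\in G$ agrees with $\Psi$ on the ball of radius $d$ about $c_+$. Then $g=g_0u$ with $g_0\in T$ and $u\in U_+$. By Lemma 2.5(a), the vectors $v_i$, $f_iv_i$ and $v_i+f_iv_i$ are eigenvectors of $g^{-1}\Psi$, so they have the same eigenvalue. Since $g^{-1}\Psi$ differs from $g_0^{-1}$ by terms of positive degree, this means $\alpha_i(g_0)=1$ for all $i$. So $g_0$ acts trivially on $\Delta_+$, and we may assume $g=u$.

Each vector in (ii) spans a line of a chamber in the ball, and is therefore an eigenvector of $u^{-1}\Psi$. This operator is unipotent on every $V_{\le n}$, so it fixes these vectors. By (ii), $u$ and $\Psi$ agree on $E$.

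On $E$, any product of more than $d$ operators of positive degree vanishes. The characteristic is $0$ or larger than $d$, so the exponential, the logarithm and the Baker-Campbell-Hausdorff formula are available for such operators. Now $u$ is a product of elements $x_\alpha(c)=\exp(ce_\alpha)$ with $\alpha$ positive. Hence $\log(u|_E)$ is induced by an element of $\mathfrak m\otimes k$. On the other hand,
$$\log(u|_E)=\log(\Psi|_E)=(\lambda^b-1)\,\Theta_1|_E.$$
Taking components of degree $\beta$ contradicts (i). ∎

**5.5 Corollary.** *Let $A$ be of indefinite type and let $k$ be finite of characteristic at least $p_0$. Then $\overline G$ has uncountable index in a topologically simple closed subgroup of $\operatorname{Aut}(\Delta_+)$.*

*Proof.* Let $L$ be the group of Proposition 3.5 for $\mathcal T=\{\Theta(1)\}$. It contains $\Psi$, so $L\neq\overline G$. The space $L/\overline G$ is compact, because $\overline G$ is transitive on the chambers. If it were countable, then $\overline G$ would be open in $L$ by Baire's theorem, and hence of finite index. This is impossible in the infinite topologically simple group $L$. ∎

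## References

[AB08] P. Abramenko and K. S. Brown. *Buildings: Theory and Applications*. Graduate Texts in Mathematics 248, Springer, 2008.

[Bi25] S. Bischof. Uncountably many 2-spherical groups of Kac-Moody type of rank 3 over $\mathbb F_2$. arXiv:2504.17513.

[BCM21] S. Bischof, A. Chosson and B. Mühlherr. On isometries of twin buildings. arXiv:2303.18035.

[BM23] S. Bischof and B. Mühlherr. Isometries of wall-connected twin buildings. arXiv preprint, March 2023.

[BuM00] M. Burger and S. Mozes. Groups acting on trees: from local to global structure. *Publ. Math. IHÉS* 92 (2000), 113–150.

[Ca97] R. Camina. Subgroups of the Nottingham group. *J. Algebra* 196 (1997), 101–113.

[CT26] P.-E. Caprace and A. Thom. On the Howe-Moore property for automorphism groups of buildings. arXiv:2606.27993.

[C+26] I. Castellano, J. Fariña-Asategui, M. E. Garciarena, B. Marchionna, M. Quick, C. D. Reid, S. M. Smith, S. Tornier, M. Vannacci and J. S. Wilson. Uncountably many local isomorphism types of compactly generated simple groups. arXiv:2609.17410.

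[CP22] M. Cederwall and J. Palmkvist. Tensor hierarchy algebra extensions of over-extended Kac-Moody algebras. *Comm. Math. Phys.* 389 (2022), 571–620.

[DJ02] J. Dymara and T. Januszkiewicz. Cohomology of buildings and their automorphism groups. *Invent. Math.* 150 (2002), 579–627.

[Hu90] J. E. Humphreys. *Reflection Groups and Coxeter Groups*. Cambridge University Press, 1990.

[IM65] N. Iwahori and H. Matsumoto. On some Bruhat decomposition and the structure of the Hecke rings of $p$-adic Chevalley groups. *Publ. Math. IHÉS* 25 (1965), 5–48.

[Ka90] V. G. Kac. *Infinite Dimensional Lie Algebras*. Third edition, Cambridge University Press, 1990.

[Ma18] T. Marquis. *An Introduction to Kac-Moody Groups over Fields*. European Mathematical Society, 2018.

[MZ08] J. Morita and K. Zhao. Automorphisms and derivations of Borel subalgebras and their nilradicals in Kac-Moody algebras. arXiv:0806.4922.

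[MR95] B. Mühlherr and M. Ronan. Local to global structure in twin buildings. *Invent. Math.* 122 (1995), 71–81.

[RR06] B. Rémy and M. Ronan. Topological groups of Kac-Moody type, right-angled twinnings and their lattices. *Comment. Math. Helv.* 81 (2006), 191–219.

[Sm17] S. M. Smith. A product for permutation groups and topological groups. *Duke Math. J.* 166 (2017), 2965–2999.

[Ti64] J. Tits. Algebraic and abstract simple groups. *Ann. of Math.* 80 (1964), 313–329.

[Ti74] J. Tits. *Buildings of Spherical Type and Finite BN-Pairs*. Lecture Notes in Mathematics 386, Springer, 1974.

[Ti87] J. Tits. Uniqueness and presentation of Kac-Moody groups over fields. *J. Algebra* 105 (1987), 542–573.

[Ti92] J. Tits. Twin buildings and groups of Kac-Moody type. In *Groups, Combinatorics and Geometry (Durham, 1990)*, Cambridge University Press, 1992, 249–286.

[We09] R. M. Weiss. *The Structure of Affine Buildings*. Annals of Mathematics Studies 168, Princeton University Press, 2009.
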